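\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Partial regularity for heat-conducting compressible fluids]{Partial regularity of large weak solutions to the compressible Navier--Stokes--Fourier system}
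\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q30, 76N10; Secondary: 35B65}
\keywords{compressible Navier--Stokes--Fourier system, suitable weak solutions, partial regularity, relative energy, particle trajectories}

\begin{abstract}
We prove a partial regularity theorem for a viscous, compressible, heat-conducting fluid in three dimensions, with a stiff cold pressure and radiation. For arbitrarily large smooth data, every suitable weak solution is infinitely differentiable on an open set which carries the whole mass of the fluid at each time. No bound on the density or the temperature is assumed. We also show that suitable weak solutions exist on any time interval. The proof rests on an $\epsilon$-regularity criterion in long thin tubes around particle trajectories.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns the regularity of large weak solutions to the equations of a viscous, compressible, and heat-conducting fluid. We show that such a flow stays smooth around almost every fluid particle. Precisely, we consider in $[0,T)\times\bT^3$, where $T<\infty$, the Navier--Stokes--Fourier system
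\begin{equation}\label{nsf}
\begin{aligned}
&\rho_t+\Div(\rho u)=0,\\
&(\rho u)_t+\Div(\rho u\otimes u)+\nabla(P+\pi)=\Div\bS(\nabla u),\\
&e_t+\Div(eu)-\Div(\kappa(\theta)\nabla\theta)=\Phi(u)-\pi\Div u.
\end{aligned}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$, and the temperature $\theta$. The viscous stress and the viscous heating are
\[
\bS(\nabla u)=\mu\big(\nabla u+\nabla u^T-\tfrac23\Div u\,I\big)+\nu\Div u\,I,\qquad \Phi(u)=\bS(\nabla u):\nabla u,
\]
with constants $\mu>0$ and $\nu\ge0$. The cold pressure, the thermal pressure, the thermal energy, and the heat conductivity are
\begin{equation}\label{laws}
P=\rho^\gamma,\quad \pi=\rho\theta+\tfrac13\theta^4,\quad e=\rho\theta+\theta^4,\quad \kappa=1+\theta^\beta,\qquad \gamma>3,\quad\beta\ge6 .
\end{equation}
The terms with $\theta^4$ account for radiation. The initial data are of any size and satisfy
\begin{equation}\label{data}
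\rho_0,u_0,\theta_0\in C^\infty(\bT^3),\qquad \rho_0>0,\quad\theta_0>0 .
\end{equation}

For systems of this type, smooth solutions exist for a short time by Nash \cite{Nash}, and globally near an equilibrium by Matsumura and Nishida \cite{MN}. Weak solutions with large data were constructed by Lions \cite{Lions} and by Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP} for barotropic fluids, and by Feireisl \cite{F} and Feireisl and Novotn\'y \cite{FN} for heat-conducting ones. What is known about their regularity is conditional. They agree with the smooth solution for as long as it exists \cite{FN12}, and the smooth solution can be continued under a priori bounds such as those in \cite{FWZ}. For other constitutive laws, singularities do form; see \cite{MRRS} and the preprint \cite{Impl}.

For incompressible fluids, Scheffer \cite{Sch} and Caffarelli, Kohn, and Nirenberg \cite{CKN} proved that suitable weak solutions are regular outside a small closed set. Our goal is an unconditional statement of this nature for \eqref{nsf}.

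We need some notation. We write $\|\cdot\|_{i,j}$ for the norm of $L_{i,j}$, the space with exponent $i$ in time and $j$ in space, and $\|\cdot\|_j=\|\cdot\|_{j,j}$. Set
\begin{gather*}
\eta=\rho\log\theta+\tfrac43\theta^3,\qquad E_0=\tfrac12\rho|u|^2+\tfrac{1}{\gamma-1}P,\\
\cK=\theta+\tfrac{1}{\beta+1}\theta^{\beta+1},\qquad \cK_1=\log\theta+\tfrac1\beta\theta^\beta,\qquad \Lambda=\log\theta+\theta^{\beta/2}.
\end{gather*}
When no arguments are shown, these functions are evaluated at $(\rho,\theta)$. The physical entropy per unit volume is $\eta-\rho\log\rho$.

\begin{definition}\label{def}
A triple $(\rho,u,\theta)$ with $\rho\ge0$ and $\theta>0$ a.e. is a \emph{suitable weak solution} if the following hold.

(i) We have $\rho\in C([0,T);L_1)$, $\ E_0,\theta^4\in L_{\infty,1}$, $\ u,\nabla u,\Lambda,\nabla\Lambda\in L_2$, and $P\in L_{s_0}$ for some $s_0>4/3$.

(ii) The first two equations of \eqref{nsf} hold. There are a finite measure $\fD\ge0$ and a finite vector measure $\fF$ on $[0,T)\times\bT^3$ such that
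\begin{align}
&(E_0)_t+\Div\big((E_0+P+\pi)u-\bS(\nabla u)u-\fF\big)+\Phi(u)+\fD=\pi\Div u,\label{mech}\\
&e_t+\Div(eu)-\Delta\cK=\Phi(u)+\fD-\pi\Div u,\label{therm}\\
&\eta_t+\Div(\eta u)-\Delta\cK_1\ge\Phi(u)/\theta+\kappa|\nabla\log\theta|^2-\rho\Div u.\label{entr}
\end{align}
All five relations are understood in the sense of distributions, with the initial values given by \eqref{data}.

(iii) There is a constant $N_0$ with the following property. Let $I$ be a relatively open interval in $[0,T)$, let $B(t)$ be balls of radius at most $1/4$ which depend continuously on $t\in I$, and let $U=\{(t,x):t\in I,\ x\in B(t)\}$. If $\varsigma>0$ and
\[
|B(t)\cap\{\rho(t)=0\}|\le\varsigma^3\le|B(t)|/4\quad\text{for all }t\in I,
\]
then $|\fF|(U)\le N_0\varsigma\,\fD(U)$.
\end{definition}

\begin{remark}
The measure $\fD$ is mechanical energy which turns into heat anomalously. The sum of \eqref{mech} and \eqref{therm} is the local conservation of energy, and \eqref{entr} is the second law of thermodynamics. The natural case is $\fF=0$, where (iii) is void. We allow $\fF$ because approximate velocities need not converge strongly in a vacuum. By (i) and interpolation, $\theta\in L_{\beta+8/3}$, and so $e,\pi\in L_2$. Since $\rho,\nabla u\in L_2$, the continuity equation can be renormalized \cite{DL}.
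\end{remark}

A point of $[0,T)\times\bT^3$ is \emph{regular} if, in a relative neighborhood of it, $\rho,u,\theta$ are of class $C^\infty$ in $(t,x)$ and $\rho,\theta>0$. There $\fF=0$ by (iii) and $\fD=0$ by \eqref{mech}, so \eqref{nsf} holds classically. The other points form the relatively closed \emph{singular set} $\Sigma$, with time slices $\Sigma(t)$. The main theorem says that $\Sigma$ carries no mass.

\begin{theorem}\label{thm1}
Assume \eqref{laws} and \eqref{data}, and let $(\rho,u,\theta)$ be a suitable weak solution. Then
\[
\int_{\Sigma(t)}\rho(t,x)\,dx=0\qquad\text{for every }t\in[0,T).
\]
In particular, almost every point at which the density is positive is regular.
\end{theorem}

The second theorem shows that this applies to all data.

\begin{theorem}\label{thm2}
Under \eqref{laws} and \eqref{data}, a suitable weak solution exists for every $T<\infty$.
\end{theorem}

Let us put these results in context. We know of no earlier partial regularity theorem for large weak solutions of a heat-conducting compressible fluid. The dimension bound of Hu \cite{Hu}, for isentropic flows, concerns the set where the kinetic energy of a sequence of solutions concentrates, and not smoothness.

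In contrast with \cite{CKN}, we do not estimate the dimension of $\Sigma$. The density is transported and not smoothed, so a singularity may leave a trace on every particle which meets it. We also make no claim inside a vacuum. The restrictions on $\gamma$ and $\beta$ make the fluxes in \eqref{mech} and \eqref{therm} integrable. They exclude the value $\gamma=5/3$ which appears in \cite{FN}.

The proof has two parts. Regularity at a point depends on the whole past of the particle located there. We therefore work in tubes of radius $R\to0$ and of fixed length in time. The first part is an $\epsilon$-regularity criterion in such tubes, uniform in $R$. We compare the solution with its own density-weighted mollifications at rapidly decreasing scales, and show that the distance decays faster than any power of the scale.

The second part verifies the criterion along almost every trajectory. Here the temperature is the difficulty. Its mean value in the tube cannot be removed by a change of frame, and the heat source is only a measure. We first run the mechanical half of the iteration alone, for finitely many steps. This shows that near the trajectory the density and the heat source are independent of $x$, up to a power of the distance. A Gaussian test function then bounds the temperature from both sides.

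Several tools are borrowed. The relative energies come from \cite{Daf,FJN,FN12}. Density-weighted averages are due to Favre \cite{Fav}; for filtering of compressible flows see also \cite{DE}. The choice of scales is that of Nash--Moser schemes \cite{Mos}. For incompressible flows, rescaling along trajectories was used by Vasseur \cite{Vas}, and Robinson and Sadowski \cite{RS} showed that almost every trajectory avoids the singular set.

Section \ref{s2} collects the relative energy relations and two preliminary estimates. The $\epsilon$-regularity criterion is obtained in Section \ref{s3}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s4} and \ref{s5}.

\section{Preliminary estimates}\label{s2}

In Sections \ref{s2}--\ref{s4} a suitable weak solution is fixed. We choose $q\in(5,6)$ so close to $6$ that
\begin{equation}\label{exps}
1/\gamma+4/q<1,\qquad s:=1+2/q<s_0,
\end{equation}
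and define $p<2$ by $1/p=1/q+1/3$. Constants $N$ may always depend on $\gamma,\beta,\mu,\nu,q$, and $N_0$.

\subsection{Moving frames and relative energies}
Let $Y$ be a smooth curve, $R\le1/8$, and $0<T_1\le\min(1,T-t_0)$. Suppose that $t_0=0$, or that $\{t_0\}\times\overline{B_{2R}(Y(t_0))}$ consists of regular points. Put
\[
x=Y(t)+Ry,\qquad u=\dot Y+Rv,\qquad\sigma=R^2,\qquad g=-R\ddot Y,
\]
shift $t_0$ to $0$, and write $Q_b=[0,T_1)\times B_b$. In $Q_2$ we then have
\[
\rho_t+\Div(\rho v)=0,\qquad \sigma\big[(\rho v)_t+\Div(\rho v\otimes v)\big]+\nabla P=\Div\bB+\rho g(t),
\]
where $\bB=\bS(\nabla v)-\pi I$. Relations \eqref{mech}--\eqref{entr} hold with $v$ in place of $u$ and with the following changes. The kinetic energy is $\sigma\rho|v|^2/2$, the work $\rho g\cdot v$ is added to the right of \eqref{mech}, and $\Delta$ becomes $\sigma^{-1}\Delta$. The images of $\fD$ and $\fF$ are multiplied by $R^{-3}$ and $R^{-4}$, so that (iii) holds with the same $N_0$.

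We call $(\rho,v,\theta)$ a \emph{rescaled solution} and denote its smooth initial values by $\rho_0,v_0,\theta_0$. Until the end of Section \ref{s3} we assume that, for some $K\ge1$,
\begin{equation}\label{A}
\|P\|_{L_s(Q_2)}+\|\pi\|_{L_2(Q_2)}\le1,\qquad 1/K\le\rho_0\le K .
\end{equation}
Constants may depend on $K$, but never on $\sigma$, $T_1$, or $g$.

Given a vector field $V$ and functions $r,\Theta$ with values in $[1/(3K),3K]$, define
\begin{gather*}
w=v-V,\qquad\lambda=\Lambda(\theta)-\Lambda(\Theta),\qquad\xi=\log(\theta/\Theta),\qquad\xi_1=\max(-1,\min(\xi,1)),\\
H=\frac{P(\rho)-P(r)-P'(r)(\rho-r)}{\gamma-1},\qquad E=\frac\sigma2\rho|w|^2+H,\qquad F=\hat e-\Theta\hat\eta .
\end{gather*}
Here $\hat f=f(\rho,\theta)-f(\rho,\Theta)$. Put $\cN=|\lambda|(|\rho-r|+|\theta-\Theta|)$. For $f\in\{e,\pi,\eta\}$ we have
\begin{equation}\label{elem}
\begin{gathered}
H\asymp|\rho-r|^2+|\rho-r|^\gamma,\qquad |\theta-\Theta|^2+|\theta-\Theta|^4\le NF\le N\cN,\\
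\hat f=\frac{f_\theta(r,\Theta)}{\Lambda'(\Theta)}\lambda+O(\cN)=\Theta f_\theta(r,\Theta)\xi_1+O(\cN),\\
\cK(\theta)-\cK(\Theta)=\frac{\kappa(\Theta)}{\Lambda'(\Theta)}\lambda+O\big(\lambda^2(1+|\theta-\Theta|)\big).
\end{gathered}
\end{equation}
For $|\xi|\le1$ the statements about $\theta$ follow from Taylor's formula. For $|\xi|>1$ one uses $|\lambda|\asymp|\xi|+\theta^{\beta/2}$, $|\theta-\Theta|\asymp1+\theta$, and $\beta/2\ge3$.

\begin{lemma}\label{rel}
Let $r,V,\Theta$ be smooth in $y$, with time derivatives locally in $L_{2,\infty}$. If $r_t+\Div(rV)=0$ and $\Gamma=\sigma(V_t+V\cdot\nabla V)-g+\nabla P(r)/r$, then
\begin{multline}\label{RE}
E_t+\Div\big(Ev+(P-P(r))w-\bB w-\fF\big)+\bB:\nabla w+\fD\\
=-\rho w\cdot\Gamma-\sigma\rho\,w\otimes w:\nabla V-(\gamma-1)H\Div V .
\end{multline}
Moreover, with $j=\kappa(\theta)(\Theta\nabla\xi+\nabla\Theta)$,
\begin{multline}\label{RF}
F_t+\Div(Fv)-\sigma^{-1}\Div\big((\theta/\Theta-1)j\big)+\sigma^{-1}j\cdot\nabla\xi\\
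\le\fD+\xi_1\Phi(v)-\hat\pi\Div v-\hat\eta\,(\Theta_t+v\cdot\nabla\Theta).
\end{multline}
\end{lemma}

\begin{proof}
From the rescaled form of \eqref{mech} subtract the momentum equation multiplied by $V$. Add the continuity equation multiplied by $\sigma|V|^2/2-P'(r)/(\gamma-1)$, and the identity
\[
P(r)_t+\Div(P(r)v)=P'(r)(w\cdot\nabla r-r\Div V)+P(r)\Div v .
\]
This gives \eqref{RE}.

For $f=e(\rho,\Theta)-\Theta\eta(\rho,\Theta)$, the continuity equation gives
\[
f_t+\Div(fv)=-\eta(\rho,\Theta)(\Theta_t+v\cdot\nabla\Theta)-\tfrac13\Theta^4\Div v .
\]
Subtract this identity and $\Theta$ times \eqref{entr} from \eqref{therm}. Since $1-\Theta/\theta\le\xi_1$, we get \eqref{RF}.
\end{proof}

Because $\Phi(w)=\mu|\nabla w|^2+(\mu/3+\nu)(\Div w)^2+\mu\Div(w\cdot\nabla w-w\Div w)$, every cut-off function $\phi\ge0$ satisfies
\begin{equation}\label{korn}
\int\phi\,\Phi(w)\ge\mu\int\phi|\nabla w|^2-N\int|\nabla\phi||w||\nabla w| .
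\end{equation}
We shall also use H\"older's inequality in the form
\begin{equation}\label{hold}
\iint f_1^{s/2}f_2^{1-s/2}|f_3|\le\|f_1\|_s^{s/2}\|f_2\|_{\infty,1}^{1/2-1/q}\|f_3\|_{2,q}.
\end{equation}

\subsection{A Caccioppoli type estimate}
\begin{lemma}\label{cacc}
Let $\bar\rho\in[1/K,K]$ be a constant. Suppose that in $Q_2$
\[
\|v\|_{2,p}+\|\nabla v\|_{2,p}+\|\pi\|_2+\sup_{B_2}\big(|\rho_0-\bar\rho|+\sqrt\sigma|\nabla v_0|\big)\le\epsilon,
\]
where $\epsilon$ is small depending on $K$. Then there is $c=c(t)$ such that, for $(r,V)=(\bar\rho,c)$ and with norms taken in $Q_1$,
\[
\|c\|_2^2+\|E\|_{\infty,1}+\|w\|_2^2+\|\nabla w\|_2^2+\fD(Q_1)\le N\epsilon^{1/3}\big(1+\fD(Q_2)\big).
\]
\end{lemma}

\begin{proof}
Renormalize the continuity equation with a smooth function $b\ge0$ which equals $1$ on $[0,1/(2K)]$ and vanishes on $[1/K,\infty)$. Since $b(\rho_0)=0$, we get
\[
|B_{3/2}\cap\{\rho(t)\le1/(2K)\}|\le N\epsilon\qquad\text{for all }t.
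\]
Hence $|\fF|(Q_{3/2})\le N\epsilon^{1/3}\fD(Q_2)$.

Take $\phi\in C_0^\infty(B_{3/2})$ with $0\le\phi\le1$, $\phi=1$ in $B_1$, and $|\nabla\phi|\le N\phi^{3/4}$. Then $\int\rho\phi\ge1/N$. Set
\[
c=\int\rho v\phi\Big/\int\rho\phi,\qquad Z=1+\|E\phi\|_{\infty,1}.
\]
We have $\|P\phi\|_{\infty,1}\le NZ$ and $\|v\|_{2,q}\le N\epsilon$. Interpolating the $L_{q'}$ norm of $\rho\phi$ between $L_1$ and $L_\gamma$ gives
\[
\|c\|_2+\|w\|_{2,q}\le N\epsilon Z^{1/(q\gamma-q)}\le N\epsilon Z^{1/10}.
\]
Now test \eqref{RE} with $\phi$. Its right-hand side drops out, because $\Gamma$ does not depend on $y$ and $\int\rho w\phi=0$. The initial term is at most $N\epsilon^2$. By \eqref{exps} and \eqref{hold},
\begin{align*}
\sigma\iint\rho|w|^2|v||\nabla\phi|&\le N\|\sqrt{\sigma\rho\phi}\,w\|_{\infty,2}\|P\phi\|_{\infty,1}^{1/(2\gamma)}\|w\|_{2,q}\|v\|_{2,q}\le N\epsilon Z,\\
\iint P(|v|+|w|)|\nabla\phi|&\le N\|P\phi\|_{\infty,1}^{1/2-1/q}\big(\|v\|_{2,q}+\|w\|_{2,q}\big)\le N\epsilon Z .
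\end{align*}
Apart from $\fF$, the other flux terms and the error in \eqref{korn} are bounded by $N\iint(1+\pi+|\nabla v|)(|v|+|w|)\le N\epsilon Z$. The term $\phi\pi\Div w$ is handled by Young's inequality. Therefore
\[
\|E\phi\|_{\infty,1}+\iint\phi|\nabla w|^2+\fD(Q_1)\le N\epsilon Z+N\epsilon^{1/3}\fD(Q_2),
\]
and for small $\epsilon$ we absorb $N\epsilon\|E\phi\|_{\infty,1}$.
\end{proof}

\subsection{Mollifiers of high order}
Fix an even, nonnegative kernel in $C_0^\infty(B_1)$ with integral $1$. Let $J_0$ be the convolution with its dilate to the scale $h/n$, and let
\[
J=J_{h,n}=1-(1-J_0)^n,\qquad [J,b]f=J(bf)-bJf .
\]
The kernel of $J$ is smooth and supported in $B_h$. In the next lemma all norms are in space. Those of $f$ and $b$ are taken in a ball, and the others in the concentric ball whose radius is smaller by $h$.

\begin{lemma}\label{moll}
With constants depending on $n$ and $k$,
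\begin{gather*}
\|Jf\|_{C^k}\le Nh^{-k-3}\|f\|_1,\quad\|f-Jf\|_{C^k}\le Nh^n\|D^nf\|_{C^k},\quad\|f-Jf\|_2\le Nh\|\nabla f\|_2,\\
\|[J,b]f\|_2+h\|\nabla[J,b]f\|_2\le Nh\|\nabla b\|_\infty\|f\|_2,\\
\|\nabla[J,b]f\|_2\le Nh\|\nabla b\|_{C^1}\big(\|f\|_2+\|\nabla f\|_2\big).
\end{gather*}
If $|\psi|\le1$ and $\psi$ is supported in the smaller ball, then
\begin{equation}\label{comm}
\|\psi\nabla[J,b]f\|_2\le N\|\nabla b\|_{C^1}\Big(\|\psi(f-Jf)\|_2+h(1+\|\nabla\psi\|_\infty)\|f\|_2\Big).
\end{equation}
\end{lemma}

\begin{proof}
All but the last estimate follow from Taylor's formula and Young's inequality. Let $\zeta$ be the kernel of $J$ and $\zeta_{ik}=\partial_i(y_k\zeta)$. Expanding $b$, we find that
\[
\partial_i[J,b]f+\sum_k\partial_kb\,(\zeta_{ik}*f)
\]
has $L_2$ norm at most $Nh\|D^2b\|_\infty\|f\|_2$.

The symbol $j_0(z)$ of $J_0$ is real. It satisfies $1-j_0\ge N^{-1}\min(1,h^2|z|^2)$ and $|z||\nabla j_0|\le N\min(1,h^2|z|^2)$. Hence the symbol of $\zeta_{ik}$ is bounded by $N(1-j_0)^n$, and Plancherel's theorem gives
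\[
\|\zeta_{ik}*(\psi f)\|_2\le N\|(1-J)(\psi f)\|_2 .
\]
Moving $\psi$ through either convolution costs $Nh\|\nabla\psi\|_\infty\|f\|_2$.
\end{proof}

\section{Smooth approximations and an $\epsilon$-regularity criterion}\label{s3}

For an absolutely continuous function $a=a(t)$ let $\Omega_a=\{0\le t<T_1,\ |y|<a(t)\}$. With norms taken in $\Omega_a$, we measure the quality of an approximation by
\begin{align*}
\cE(r,V;a)^2&=\|E\|_{\infty,1}+\|w\|_2^2+\|\nabla w\|_2^2+\fD(\Omega_a),\\
\cF(\Theta;a)^2&=\|F\|_{\infty,1}+\sigma^{-1}\big(\|\lambda\|_2^2+\|\nabla\lambda\|_2^2\big).
\end{align*}
Its smoothness is measured by
\[
[\Theta]_k=\|D^k\Theta\|_\infty+\sigma^{-1/2}\|D^k\Theta\|_{2,\infty},\qquad[r,V]_k=\|D^kr\|_\infty+[\sqrt\sigma V]_k .
\]
For $m\ge20$ and $\ell\in(0,1)$ put
\[
n=n(m)=\lceil50m(m+5)\rceil,\qquad\iota=1/(50m),\qquad\delta=\ell^m,\qquad d=\ell^{1/4}.
\]
We say that $\Theta$ is \emph{$(\ell,m)$-regular} in $\Omega_a$ if $1/2\le a\le1$ and
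\[
1/(2K)\le\Theta\le2K,\qquad[\Theta]_1+[\Theta]_2\le1,\qquad[\Theta]_k\le\ell^{-k-1}\quad(1\le k\le n+2).
\]
The pair $(r,V)$ is \emph{$(\ell,m)$-regular} if the same holds for $r$ and $[r,V]_k$, and in addition $|V|\le-a'$ in $\Omega_a$ and $\|a'\|_2\le1$. No equation and no regularity in time is required.

In the next two lemmas, $N$ may depend on $m$ and on the $C^n$ norm of $\nabla(\rho_0,\sqrt\sigma v_0,\theta_0)$. The number $\ell$ is small depending on these quantities and on $K$.

We use $J=J_{h,n}$ with $h=\ell^{1+\iota}$ or $h=\ell^{1+2\iota}$. A function is called \emph{negligible} if its spatial $C^2$ norm is at most $N\ell\delta$ in $L_2(dt)$. Since $\|Jf\|_{C^2}\le N\ell^{-6}\|f\|_1$ at each time, the following are negligible:
\begin{itemize}
\item[(a)] $Jf$, if $\|f\|_{2,1}\le N\delta^2$;
\item[(b)] $Jf_1\,Jf_2$, if $\|f_1\|_{\infty,1}+\|f_2\|_{2,1}\le N\delta$;
\item[(c)] $f-Jf$, if $f$ is one of the smooth expressions below in functions which are regular at the scale $h\ell^{-\iota}$.
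\end{itemize}
For (c) we use $\iota n\ge m+5$ and the usual product and composition estimates, which are linear in the highest norm. If the inputs are bounded in time, these estimates hold in $L_\infty(dt)$.

The first lemma improves the approximation of the density and the velocity.

\begin{lemma}\label{mstep}
Let $(\tilde r,\tilde V)$ be $(\ell,m)$-regular in $\Omega_a$ with $\cE(\tilde r,\tilde V;a)\le\delta$. Assume one of the following.
\begin{itemize}
\item[(i)] $\|\pi-\pi(\rho,\theta_*)\|_2\le\ell\delta$ for some $\theta_*=\theta_*(t)$ with $\int\theta_*^2\,dt\le1$.
\item[(ii)] $\cF(\tilde\Theta;a)\le\delta$ for some $(\ell,m)$-regular $\tilde\Theta$.
\end{itemize}
Let $h=\ell^{1+\iota}$, $r=J\rho$, and $V=J(\rho v)/r$. Then in $\Omega_{a-d}$
\begin{equation}\label{minc}
[r-\tilde r,V-\tilde V]_k\le\ell^{m-7}\ \ (0\le k\le2),\qquad[r,V]_k\le h^{-k-1}\ \ (1\le k\le n(m+1)+2).
\end{equation}
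Moreover $\cE(r,V;a_1)\le\ell^{1/4}\delta$, where $a_1(t)=a(t)-3d-\int_0^t\sup_{|y|<a-d}|V-\tilde V|$.
\end{lemma}

\begin{proof}
Tildes denote quantities formed with the given approximation. Put $\tilde\varrho=\rho-\tilde r$ and $\varrho=\rho-r$. New quantities are estimated in $\Omega_{a-d}$.

\emph{Step 1: Expansions.} We have
\[
r-\tilde r=J\tilde\varrho+(J-1)\tilde r,\qquad r(V-\tilde V)=[J,\tilde V]\rho+J(\rho\tilde w).
\]
As $\|\rho\tilde w\|_{2,1}+\sqrt\sigma\|\rho\tilde w\|_{\infty,1}\le N\delta$, the first part of \eqref{minc} follows. So does
\begin{equation}\label{Vexp}
V-Jv=\tilde r^{-1}\big([J,\tilde V]\tilde\varrho+[J,\tilde r]\tilde w\big)+\text{negligible}.
\end{equation}
For the second part of \eqref{minc}, fix $y_0$ and put $V_0=\tilde V(t,y_0)$. Then $V-V_0=J(\rho(v-V_0))/J\rho$. The mean of $\rho$ over $B_h(y_0)$ is at most $N$. The mean of $\rho|v-V_0|$ is bounded by a function of $t$ which is $O(1)$ in $L_2$ and $O(\sigma^{-1/2})$ in $L_\infty$. Thus $[r,V]_k\le N(k)h^{-k}$ for every $k\ge1$.

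By Lemma \ref{moll}, \eqref{Vexp}, and $v-Jv=(1-J)\tilde w+\text{negligible}$,
\begin{equation}\label{wpre}
\|w\|_2\le N\ell\delta,\qquad\|\nabla w\|_2+\|w\|_{2,q}\le N\delta .
\end{equation}

Next let $z=\sqrt\sigma(v-\tilde V(t,0))$, $U=(\rho,\rho z)$, and $f(U)=\rho z\otimes z+P(\rho)I$. Define $\tilde U$ in the same way from $(\tilde r,\tilde V)$. Then $|U-\tilde U|\le N(\tilde E^{1/2}+\tilde E)$, and the Taylor remainder of $f$ at $\tilde U$ is $O(\tilde E)$. It follows that $\|JU-\tilde U\|_{\infty,2}\le N\delta$ and
\[
Jf(U)-f(JU)=[J,f'(\tilde U)](U-\tilde U)+\text{negligible}.
\]
Consequently
\begin{equation}\label{Epre}
\|E\|_{\infty,1}\le N\delta^2,\qquad\|Jf(U)-f(JU)\|_2\le N\ell\delta .
\end{equation}

\emph{Step 2: The equation for $(r,V)$.} Applying $J$ to the equations gives $r_t+\Div(rV)=0$ and
\[
r\Gamma=\Div\bB_0,\qquad\bB_0=J\bB-Jf(U)+f(JU).
\]
The force $g$ has cancelled. We write $\bB-\bB_0=\bS(\nabla w)+\cR$, where
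\[
\cR=\bS(\nabla(V-Jv))+Jf(U)-f(JU)-(\pi-J\pi)I .
\]
In case (i), $\|\pi-J\pi-\theta_*\varrho\|_2\le N\ell\delta$. In case (ii), \eqref{elem} gives
\[
\pi=\pi(\tilde r,\tilde\Theta)+\tilde\Theta\tilde\varrho+\frac{\pi_\theta(\tilde r,\tilde\Theta)}{\Lambda'(\tilde\Theta)}\tilde\lambda+O(\tilde\cN),
\]
with $\|\tilde\cN\|_2\le\|\tilde\lambda\|_{2,6}\big\||\tilde\varrho|+|\theta-\tilde\Theta|\big\|_{\infty,3}\le N\delta^{5/3}$. Hence $\|\pi-J\pi-\tilde\Theta\varrho\|_2\le N\ell\delta$. In both cases $\|\nabla J\pi\|_{2,\infty}\le N$. Therefore
\[
\|\Gamma\|_{2,\infty}\le N,\qquad\|\cR\|_2\le N\delta .
\]

Let $\psi=\psi_0((|y|-a_1(t))/d)$ and $\phi=\psi^2$. Here $\psi_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Since $|V|\le-a_1'$, we have $\phi_t+V\cdot\nabla\phi\le0$. By \eqref{comm}, \eqref{Vexp}, and $\varrho=(1-J)\tilde\varrho+(1-J)\tilde r$,
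\begin{equation}\label{Rest}
\int_0^t\!\!\int\phi|\cR|^2\le\int_0^t\!\!\int k_0E\phi+N(\ell\delta/d)^2,
\end{equation}
where $k_0$ is a function of time with $\int k_0\le N$.

\emph{Step 3: Large densities.} Let $b\ge0$ be a $C^1$ function with $b(\rho)=0$ for $\rho\le5K$ and $b(\rho)=P^{2/q}$ for $\rho\ge6K$. By \eqref{Epre}, both $b(\rho)$ and $\rho b'(\rho)$ are $O(\delta)$ in $L_{\infty,2}$ and $O(1)$ in $L_{\infty,q/2}$. Put
\[
\chi=\psi_0((|y|-a+2d)/d),\qquad\Psi=\nabla\Delta^{-1}(\chi b(\rho)).
\]
Then $\Psi$ and $\nabla\Psi$ obey the same two bounds in $Q_1$, and $\|\Psi\|_{\infty,15}\le N$. The renormalized continuity equation reads
\[
(\chi b)_t=-\Div(\chi bv)+b(\chi_t+v\cdot\nabla\chi)+\chi(b-\rho b')\Div v .
\]
Since $q\le6$, the Calder\'on--Zygmund and Sobolev inequalities give
\[
\|(\partial_t+v\cdot\nabla)(\chi\Psi)\|_{2,q/3}\le N/d .
\]
Also $\|\rho w\|_{2,(q/3)'}\le N\delta$, by \eqref{exps} and \eqref{wpre}. We now test
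\[
\sigma\big[(\rho w)_t+\Div(\rho w\otimes v)+\rho w\cdot\nabla V\big]+\rho\big(\Gamma-\nabla P(r)/r\big)+\nabla P=\Div\bB
\]
with $\chi\Psi$. This is justified by mollification, because $P\in L_s$ and $b\in L_{s'}$. The terms in brackets contribute at most $N\delta/d$, including the boundary terms in time, which are controlled by \eqref{Epre}. The same bound holds for the terms with $\Gamma-\nabla P(r)/r$ and $\bB$. Finally,
\[
\iint P|\Psi||\nabla\chi|\le Nd^{-1}\big(\delta+\|H\|_{15/14}\big)\le N\delta/d
\]
by interpolation between $L_1$ and $L_{4/3}$. Thus $\iint_{\rho\ge6K}\chi^2P^s\le N\delta/d$. As $q>5$, \eqref{hold} yields
\begin{equation}\label{big}
\iint_{\Omega_{a-2d}\cap\{\rho\ge6K\}}P|w|\le N(\delta/d)^{1/2}\delta^{1-2/q}\delta\le Nd^{-1/2}\delta^{21/10}\le N\ell\delta^2 .
\end{equation}

\emph{Step 4: The energy estimate.} Test \eqref{RE} with $\phi$, write $\rho w\cdot\Gamma=w\cdot\Div\bB_0+\varrho w\cdot\Gamma$, and use \eqref{korn}. The initial term is at most $Nh^{2n}$. By \eqref{wpre} and \eqref{Epre},
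\[
\iint|w|\big(|\varrho|+|\nabla w|+|\cR|+|\varrho||\Gamma|\big)\le N\ell\delta^2,\qquad\sigma\iint\rho|w|^3\le N\delta^3 .
\]
Where $\rho\le6K$ we have $H+|P-P(r)|\le N|\varrho|$, and elsewhere we use \eqref{big}.

The set $\{\rho(t)<1/(4K)\}\cap B_{a(t)}$ has measure at most $N\delta^2$ for a.e. $t$, and then for all $t$ by continuity in $L_1$. Thus $|\fF|(\Omega_a)\le N\delta^{8/3}$. Since $|\nabla\phi|\le N/d$, we obtain for a.e. $t$
\[
\int(E\phi)(t)+\frac\mu2\int_0^t\!\!\int\phi|\nabla w|^2+\int_{[0,t)}\!\int\phi\,d\fD\le N\ell^{3/4}\delta^2+N\int_0^t\!\!\int\phi\big(|\nabla V|E+|\cR|^2\big).
\]
By \eqref{Rest} and Gronwall's inequality, the left-hand side is at most $N\ell^{3/4}\delta^2$. With \eqref{wpre} this gives $\cE(r,V;a_1)^2\le\ell^{1/2}\delta^2$ for small $\ell$.
\end{proof}

The second lemma passes this gain on to the temperature.

\begin{lemma}\label{tstep}
Let $1/K\le\theta_0\le K$. Suppose that in $\Omega_a$ the pair $(r,V)$ is $(\ell^{1+\iota},m)$-regular and $\tilde\Theta$ is $(\ell,m)$-regular, with
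\[
\cE(r,V;a)\le\ell^{1/4}\delta,\qquad\cF(\tilde\Theta;a)\le\delta .
\]
Let $h=\ell^{1+2\iota}$. Then there is $\Theta$ such that $\cF(\Theta;a-2d)\le\ell^{1/10}\delta$ and, in $\Omega_{a-d}$,
\begin{equation}\label{tinc}
[\Theta-\tilde\Theta]_k\le\ell^{m-7}\ \ (0\le k\le2),\qquad[\Theta]_k\le h^{-k-1}\ \ (1\le k\le n(m+1)+2).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Definition of $\Theta$.} Put $\varrho=\rho-r$, $\check e=e-e(r,\tilde\Theta)$, $\check\pi=\pi-\pi(r,\tilde\Theta)$, and
\[
b_1=\frac{e_\theta(r,\tilde\Theta)}{\Lambda'(\tilde\Theta)},\qquad b_2=\frac{\kappa(\tilde\Theta)}{\Lambda'(\tilde\Theta)},\qquad\cK^0=\cK(\tilde\Theta)+b_2\tilde\lambda .
\]
By \eqref{elem} and the Sobolev inequality,
\[
\|\check e\|_2+\|\check\pi\|_2\le N\delta,\qquad\|\tilde\cN\|_{2,1}\le N\sqrt\sigma\delta^2,\qquad\|\cK-\cK^0\|_1\le N\sigma\delta^2 .
\]
Some terms of the mollified equation \eqref{therm} are quadratically small, but are only measures in time. We collect them in
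\[
\mathfrak n=J\big(\fD+\Phi(w)-\check\pi\Div w\big)-\Div J(\check ew)+\sigma^{-1}\Delta J(\cK-\cK^0),
\]
and remove them with the corrector
\[
\omega(t)=\int_{[0,t]}\exp\big(-(t-t')/\sigma\big)\,\mathfrak n(dt').
\]
It satisfies $\omega_t=\mathfrak n-\omega/\sigma$ and $[\omega]_k\le N(k)h^{-k-5}\delta^2$. Let $\bar r=J\rho$, and define $\Theta$ by
\[
e(\bar r,\Theta)=Je-\omega .
\]

Let $\mathfrak q=Je-\omega-e(\bar r,\tilde\Theta)$. Since $|\check e|\le N\big((H+\tilde F)^{1/2}+H+\tilde F\big)$, at a.e. time $\mathfrak q$ is $O(\delta)$ in $L_2$ and $O(\ell^{m-6})$ in $C^2$. So $\Theta$ is well defined, and $\Theta-\tilde\Theta$ obeys the same bounds. By \eqref{elem} we also have
\[
\mathfrak q=[J,\tilde\Theta]\varrho+J(b_1\tilde\lambda)+\Big\{[J,\tilde\Theta]r+(J-1)\tilde\Theta^4+J\,O(\tilde\cN)-\omega\Big\}.
\]
The first two terms in braces are unchanged when functions of $t$ are subtracted from $\tilde\Theta$ and $\tilde\Theta^4$. Hence the expression in braces is $\sqrt\sigma$ times a negligible function. This proves the first part of \eqref{tinc}. It also shows that
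\[
\mathfrak e:=\Lambda(\Theta)-\Lambda(\tilde\Theta)-J\tilde\lambda=b_1^{-1}\big([J,\tilde\Theta]\varrho+[J,b_1]\tilde\lambda\big)+\sqrt\sigma\cdot\text{negligible}.
\]
The second part of \eqref{tinc} is obtained as in Lemma \ref{mstep}, from
\[
e(\bar r,\Theta)-e(\bar r,\Theta_0)=J\big(e-e(\rho,\Theta_0)\big)-\omega,\qquad\Theta_0=\tilde\Theta(t,y_0).
\]

Lemma \ref{moll} gives $\|\mathfrak e\|_2\le N\sqrt\sigma\ell\delta$ and $\|\nabla\mathfrak e\|_2\le N\sqrt\sigma\ell^{1/4}\delta$. Now $\lambda=(1-J)\tilde\lambda-\mathfrak e$, and
\[
\cR_1:=J\cK^0-\cK(\Theta)=[J,b_2]\tilde\lambda-b_2\mathfrak e+\sqrt\sigma\cdot\text{negligible}.
\]
Therefore
\begin{equation}\label{lpre}
\|\lambda\|_2\le N\sqrt\sigma\ell\delta,\qquad\|\nabla\lambda\|_2\le N\sqrt\sigma\delta,\qquad\|\nabla\cR_1\|_2\le N\sqrt\sigma\ell^{1/4}\delta .
\end{equation}
From now on $\cN$ is formed with $\bar r$ and $\Theta$. The function $|\rho-\bar r|+|\theta-\Theta|$ is $O(\delta)$ in $L_{\infty,2}$ and $O(\delta^{2/3})$ in $L_{\infty,3}$. Thus
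\begin{equation}\label{Npre}
\|\cN\|_{2,1}\le N\sqrt\sigma\ell\delta^2,\qquad\|\cN\|_2\le N\sqrt\sigma\delta^{5/3}\le N\sqrt\sigma\ell\delta .
\end{equation}

\emph{Step 2: The equation for $\Theta$.} Write $f_1\approx f_2$ if $\sqrt\sigma(f_1-f_2)$ is $O(\delta)$ in $L_2$ and $O(1)$ in $L_{2,\infty}$. Recall that $\sqrt\sigma|\nabla V|\le1$. We expand around $(r,V,\tilde\Theta)$ and apply Lemma \ref{moll} to $[J,V]\varrho$ and $[J,V]\check e$. This gives
\begin{gather*}
\Div J(\rho v)\approx\Div(\bar rV),\qquad\Div J(ev-\check ew)\approx\Div(e(\bar r,\Theta)V),\qquad\omega/\sigma\approx0,\\
J(\Phi(v)-\Phi(w))\approx\Phi(V),\qquad J(\pi\Div v-\check\pi\Div w)\approx\pi(\bar r,\Theta)\Div V .
\end{gather*}
Put $\dot\Theta=\Theta_t+V\cdot\nabla\Theta$. Differentiating the definition of $\Theta$ in time, and using the mollified forms of \eqref{therm} and of the continuity equation, we find
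\begin{equation}\label{Teq}
e_\theta(\bar r,\Theta)\dot\Theta=\sigma^{-1}\Delta\big(\cK(\Theta)+\cR_1\big)+\Phi(V)-\Theta\pi_\theta(\bar r,\Theta)\Div V+\cR_2,
\end{equation}
with $\cR_2\approx0$. Since $\cK(\Theta)+\cR_1=J\cK^0$, it follows that $\sqrt\sigma\|\dot\Theta\|_{2,\infty}\le N$. In particular, \eqref{RF} applies.

\emph{Step 3: The entropy estimate.} Test \eqref{RF} with $\phi=\psi_0((|y|-a+2d)/d)$. The initial term is at most $Nh^{2n}$. By \eqref{elem}, \eqref{Teq}, and $\Theta\eta_\theta=e_\theta$, the right-hand side of \eqref{RF} is at most
\begin{multline*}
\fD+N|\nabla w|^2-\sigma^{-1}\xi_1\Delta\big(\cK(\Theta)+\cR_1\big)\\
+N\Big(|\lambda|\big(|\cR_2|+|\nabla V||\nabla w|\big)+\cN\big(|\nabla V|+|\dot\Theta|\big)+(|\lambda|+\cN)\big(|w|+|\nabla w|\big)\Big).
\end{multline*}
The first two terms contribute at most $N\ell^{1/2}\delta^2$. By \eqref{lpre} and \eqref{Npre}, the second line contributes at most $N\ell\delta^2$. After an integration by parts, the term with $\cR_1$ contributes at most $N\ell^{1/4}\delta^2$. Since $F\le N\cN$, we also have $\iint F|\phi_t+v\cdot\nabla\phi|\le N\ell\delta^2/d$.

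It remains to treat the heat conduction terms. Moved to the left, they equal $\sigma^{-1}$ times
\begin{multline*}
\iint\phi\,\Theta\kappa(\theta)|\nabla\xi|^2+\iint\phi\,\nabla\Theta\cdot\big(\kappa(\theta)\nabla\xi-\kappa(\Theta)\nabla\xi_1\big)\\
+\iint\nabla\phi\cdot\Big((\theta-\Theta)\kappa(\theta)\nabla\xi+\big((\theta/\Theta-1)\kappa(\theta)-\xi_1\kappa(\Theta)\big)\nabla\Theta\Big).
\end{multline*}
We have $|\lambda|+|\nabla\lambda|\asymp|\lambda|+\kappa(\theta)^{1/2}|\nabla\xi|$, and $\kappa(\theta)^{1/2}\le N|\lambda|$ where $|\xi|\ge1$. So the last two integrals are bounded by
\[
Nd^{-1}\iint(|\lambda|+\cN)(|\lambda|+|\nabla\lambda|)\le N\sigma\ell\delta^2/d .
\]
Altogether $\cF(\Theta;a-2d)^2\le N\ell^{1/4}\delta^2\le\ell^{1/5}\delta^2$.
\end{proof}

Iterating the two lemmas gives the criterion.

\begin{proposition}\label{eps}
There is $\epsilon_0=\epsilon_0(K)>0$ with the following property. Assume \eqref{A}. Suppose that, for a constant $\bar\rho\in[1/K,K]$ and some $c=c(t)$,
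\begin{equation}\label{small}
\|\nabla(\rho_0,\sqrt\sigma v_0,\theta_0)\|_{C^{n(20)}(B_2)}\le1,\qquad\|c\|_2+\cE(\bar\rho,c;1)\le\epsilon_0 .
\end{equation}

(i) Suppose that $\|\pi-\pi(\rho,\theta_*)\|_{L_2(Q_1)}\le\varepsilon$, where $\varepsilon>0$ and $\int\theta_*(t)^2\,dt\le1$. Then there is a pair $(r,V)$ in $Q_{1/2}$ with $[r,V]_1+[r,V]_2\le1$ and $\cE(r,V;1/2)\le\varepsilon^{20/21}$.

(ii) Suppose that $\theta_0$ and a function $\bar\Theta=\bar\Theta(t)$ take values in $[1/K,K]$, and that $\cF(\bar\Theta;1)\le\epsilon_0$. Then $\rho,v,\theta\in C^\infty(Q_{1/2})$ and $\rho,\theta>0$ there.
\end{proposition}

\begin{proof}
Take $\ell_0$ small and $\epsilon_0=\ell_0^{20}$. The given approximations are $(\ell_0,20)$-regular in $\Omega_a$, where $a=1-\int_0^t|c|$. In the iterations below we arrange that $\ell_{k+1}\le\ell_k/2$. By \eqref{minc} and \eqref{tinc}, the total change of $a$ and of the norms of order at most two is then $O(\ell_0^{1/4})$. So the lower order conditions in the definition of regularity persist.

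For (i), apply Lemma \ref{mstep} with $m=20$ and $\ell_{k+1}=\ell_k^{1+\iota}$, for as long as $\ell_k^{21}\ge\varepsilon$. This is possible because $\ell_k^{20+1/4}\le\ell_{k+1}^{20}$. When we stop, the error is at most $\ell_k^{20}\le\varepsilon^{20/21}$.

For (ii), apply Lemmas \ref{mstep} and \ref{tstep} in turn, with $\ell_{k+1}=\ell_k^{1+2\iota}$. Since $(1+2\iota)(m+1/20)\le m+1/10$, both new errors are at most $\ell_{k+1}^{m+1/20}$. After each round we may thus keep $m$ or raise it by $1/20$. We raise it whenever $\ell_{k+1}$ is small enough for the new value. Then $m_k\to\infty$.

Fix $i$. By interpolation between the two bounds in \eqref{minc} and \eqref{tinc}, for large $k$ the $k$-th increments have seminorms of order $i$ at most $N(i)\ell_k^{(m_k-7)/2}\ell_{k+1}^{-i-1}$. This is summable in $k$. The approximations converge to the solution, so in $Q_{1/2}$ we get $\rho,\theta\in L_\infty(C^i)$ and $v\in L_2(C^i)$ for all $i$. Also $\rho,\theta\ge1/(2K)$ and $\fD=0$ there.

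The equations now show that $\rho_t,v_t,e_t\in L_1(C^i)$. So $\rho,v,\theta$ are continuous in time with values in $C^i$, and differentiating the equations gives all time derivatives.
\end{proof}

\section{Particle trajectories and proof of Theorem \ref{thm1}}\label{s4}

We return to the original variables, and fix Borel representatives of $u$, $\nabla u$, and $\theta$. Since $\rho|u|^2\in L_1$, the superposition principle \cite[Theorem 8.2.1]{AGS} applies. It gives a finite measure $\Pi$ on absolutely continuous curves with $\dot X=u(t,X)$ a.e., whose image under $X\mapsto X(t)$ is $\rho(t)\,dx$ for every $t$.

\begin{lemma}\label{traj}
If $0\le f\in L_1$, then $\int_0^Tf(t,X(t))\,dt<\infty$ for $\Pi$-a.e. $X$.
\end{lemma}

\begin{proof}
As $\rho\Div u\in L_1$, the weight $\exp(-\int_0^t|\Div u|(t',X(t'))\,dt')$ is bounded below on $[0,T)$ for a.e. $X$. Let $\vartheta(t)\,dx$ be the image of $\Pi$ multiplied by this weight. Then $0\le\vartheta\le\rho$ and
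\[
\vartheta_t+\Div(\vartheta u)=-|\Div u|\vartheta .
\]
We may renormalize \cite{DL}. With $k=\max\rho_0$,
\[
\frac d{dt}\int(\vartheta-k)_+=-\int_{\vartheta>k}\big(k\Div u+\vartheta|\Div u|\big)\le0 .
\]
Hence $\vartheta\le k$ and $\iint f\vartheta<\infty$.
\end{proof}

Extend all functions periodically, and let $\cM$ be the maximal operator in $x$. Choose $R_k\downarrow0$ so fast that the means of $|\nabla\Lambda|^2$ over balls of radius $2R_k$ converge to $|\nabla\Lambda|^2$ in $L_1$ with summable errors. Then
\[
W^2=1+|u|^2+\cM(|\nabla u|^p+|\nabla\Lambda|^p)^{2/p}+\cM(P^s+\theta^{\beta+5/2})+\sup_k\fint_{B_{2R_k}(x)}|\nabla\Lambda|^2
\]
is integrable. We set $W=\infty$ on the null set where the representatives differ from their spatial Lebesgue values. Call a trajectory \emph{good} if $W(t):=W(t,X(t))$ belongs to $L_2(0,T)$. By Lemma \ref{traj}, $\Pi$-a.e. trajectory is good.

We fix a good trajectory, suppose that it meets $\Sigma$, and let $t_*<T$ be the first time at which it does. Constants may now depend on the solution and on $X$. Put $\theta_*(t)=\theta(t,X(t))$ and $\Lambda_*=\Lambda(\theta_*)$. The Sobolev--Poincar\'e inequality gives, for a.e. $t$ and all $R>0$,
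\begin{equation}\label{poinc}
\Big(\fint_{B_R(X(t))}|u-\dot X|^q+|\Lambda-\Lambda_*|^q\Big)^{1/q}\le NRW(t).
\end{equation}
A \emph{starting time} is $0$ or any time in $[0,t_*)$. Before $t_*$ we have $\frac d{dt}\log\rho(t,X)=-\Div u(t,X)$. So there is $K_0$ such that $2/K_0\le\rho(t,X(t))\le K_0/2$ at all starting times.

For a starting time $t_0$ and $t_1\in(t_*,T)$, we rescale on $[t_0,t_1)$ with radius $R$ around a smooth curve $Y$. We choose $Y(t_0)=X(t_0)$ and $\|\dot Y-\dot X\|_2\le R^3$.

\begin{lemma}\label{start}
Let $K\ge K_0$. If $\int_{t_0}^{t_1}W^2$ is small depending on $K$, then \eqref{A} and \eqref{small} hold for all sufficiently small $R$.
\end{lemma}

\begin{proof}
Let $\bar\rho=\rho(t_0,X(t_0))$. Note that $e^2+\pi^2\le N(1+P^s+\theta^{\beta+5/2})$. By \eqref{poinc} and the smoothness at time $t_0$, for small $R$ we have \eqref{A}, the first part of \eqref{small}, and the hypothesis of Lemma \ref{cacc} with $\epsilon^2=N\int_{t_0}^{t_1}W^2$. Let
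\[
M(R)=R^{-3}\fD\big(\{t_0\le t<t_1,\ |x-X(t)|<3R\}\big).
\]
Lemma \ref{cacc} gives $M(R/6)\le N\epsilon^{1/3}(1+M(R))$. If $N\epsilon^{1/3}\le1/3$, then by iteration $M(R)\le1$ for all small $R$. One more application of Lemma \ref{cacc} gives \eqref{small}.
\end{proof}

Fix $t_0$ and $t_1$ as in this lemma for $K=K_0$, and such that $\int_{t_0}^{t_1}\theta_*^2\le1$.

\begin{lemma}\label{decay}
There are $\alpha>0$, a function $\rho_*(t)$, and a matrix function $A\in L_2(t_0,t_1)$ such that for a.e. $t\in(t_0,t_1)$ and all $R>0$
\begin{equation}\label{rdec}
\Big(\fint_{B_R(X(t))}|\rho-\rho_*(t)|^3\Big)^{1/3}\le N\min(1,R^{2\alpha}),
\end{equation}
and
\begin{equation}\label{Ddec}
\int_{[t_0,t_1)\times\bT^3}\operatorname{dist}(x,X(t))^{-3}\big(|\nabla u-A(t)|^2\,dx\,dt+d\fD\big)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lambda'$ is bounded below, \eqref{poinc} shows that the rescaled solution satisfies $\|\theta-\theta_*\|_2\le NR$. Both $\theta$ and $\theta_*$ are bounded in $L_{17/2}(Q_2)$, and $\rho$ is bounded in $L_4(Q_2)$. By interpolation, there is $\alpha_1\in(0,1)$ such that
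\[
\|\pi-\pi(\rho,\theta_*)\|_2\le N\|\theta-\theta_*\|_8\le NR^{2\alpha_1}.
\]
For small $R$, Proposition \ref{eps} (i) gives $(r,V)$ with $\cE(r,V;1/2)\le R^{\alpha_1}$. With $b=R^{\alpha_1/2}$ it follows that
\begin{multline*}
\operatorname*{ess\,sup}_t\fint_{B_b}|\rho-r(t,0)|^3+\int\!\!\fint_{B_b}|\nabla v-\nabla V(t,0)|^2+b^{-3}\fD(Q_b)\\
\le N\big(b^2+b^{-3}R^{2\alpha_1}\big)\le Nb .
\end{multline*}
In the original variables, $Q_b$ contains the tube of radius $bR/2$ around $X$, and $\nabla_yv=\nabla_xu$. So in every thin tube around $X$, the three quantities on the left are bounded by a positive power of the radius.

Hence the means of $\rho$ and $\nabla u$ over dyadic balls converge at a geometric rate, in $L_\infty(dt)$ and $L_2(dt)$ respectively. Their limits $\rho_*$ and $A$ satisfy \eqref{rdec}, and summation over dyadic shells gives \eqref{Ddec}.
\end{proof}

For $t<t_*$ we have $\rho_*(t)=\rho(t,X(t))$. Let $G_\tau$ be the heat kernel at time $\tau$, and put
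\[
\av f_{t,\tau}=\int_{\mathbb R^3}f(t,x)G_\tau(x-X(t))\,dx .
\]
The next lemma is the key estimate for the temperature.

\begin{lemma}\label{temp}
There is $K\ge K_0$ with the following property. For each $\epsilon>0$ there is a starting time $t'\ge\max(t_0,t_*-\epsilon)$ such that $\bar\theta=\theta_*(t')\in[2/K,K/2]$, and for every small $R$ there is $t_R>t_*$ with
\[
\av F_{t,R^2}\le\epsilon\qquad\text{for a.e. }t\in(t',t_R).
\]
Here $F$ is formed with the constant $\Theta=\bar\theta$.
\end{lemma}

\begin{proof}
In Steps 1--3 we assume $t_*>0$. We take $t_0<t'<t<t_*$, with $t'$ and $t$ outside a null set. The symbol $o(1)$ denotes quantities which tend to $0$ as $t'\uparrow t_*$, uniformly in $t$ and $\tau_0$. Set
\[
\varkappa=\frac{\kappa(\theta_*)}{\rho_*+4\theta_*^3}\asymp1+\theta_*^{\beta-3}\in L_1(t_0,t_*),\qquad\tau(t'')=\tau_0+\int_{t''}^t\varkappa,
\]
where $\tau_0>0$. On $(t',t)$ we use the periodization of $G=G_\tau(x-X)$ as a test function. It satisfies
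\[
G_t+\dot X\cdot\nabla G+\varkappa\Delta G=0,\qquad\sqrt\tau|\nabla G_\tau|+\tau|\Delta G_\tau|\le NG_{2\tau}.
\]
Gaussian means are superpositions of means over balls. So \eqref{poinc} and \eqref{rdec} hold for them with $R=\sqrt\tau$, and $\av{e^2+\pi^2+\rho^2+\theta^8}\le NW^2$. The periodized $G$ is at most $N\operatorname{dist}(x,X)^{-3}$. Hence, by \eqref{Ddec} and the definition of $\tau$,
\begin{equation}\label{o1}
\int_{t'}^t\!\!\int G\big(|\nabla u|^2+\fD\big)=o(1),\qquad\int_{t'}^t\varkappa\,\tau^{\alpha-1}=o(1).
\end{equation}

\emph{Step 1: The upper bound.} By \eqref{therm},
\[
\av e_{t,\tau_0}-\av e_{t',\tau(t')}=\iint e(u-\dot X)\cdot\nabla G+\big(\Phi(u)+\fD-\pi\Div u\big)G+(\cK-\varkappa e)\Delta G .
\]
The first two terms are $o(1)$. In the third we may subtract any function of time from $\cK-\varkappa e$. By the choice of $\varkappa$, the function $\cK(\theta)-\varkappa e(\rho_*,\theta)$ has a critical point at $\theta_*$. Considering separately $\theta\le\theta_*/2$, $\theta\ge2\theta_*$, and the range between, we get
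\[
\big|\cK-\varkappa e-\cK(\theta_*)+\varkappa e(\rho_*,\theta_*)\big|\le N(1+\theta+\theta_*)|\Lambda-\Lambda_*|^2+\varkappa|\rho-\rho_*|\theta .
\]
Let $M(t)$ be $1$ plus the essential supremum of $\av e_{t'',\tau}$ over $t''\in(t',t)$ and $\tau>0$. It is finite because $t<t_*$, and it bounds $\theta_*^4$ and $\av{\theta^4}$. H\"older's inequality and \eqref{o1} give
\begin{equation}\label{up}
\av e_{t,\tau_0}\le\av e_{t',\tau(t')}+o(1)M(t)^{1/4}.
\end{equation}
For fixed $t'$, the first term on the right is bounded independently of $\tau(t')$. So $M$, $\theta_*$, and $\varkappa$ remain bounded as $t\uparrow t_*$.

\emph{Step 2: The lower bound.} Let $\tau_0\le1$. By \eqref{entr},
\[
\av\eta_{t,\tau_0}-\av\eta_{t',\tau(t')}\ge\iint\eta(u-\dot X)\cdot\nabla G-\rho\Div u\,G+(\cK_1-\varkappa\eta)\Delta G .
\]
The function $\cK_1(\theta)-\varkappa\eta(\rho_*,\theta)$ also has a critical point at $\theta_*$. Its second derivative with respect to $\log\theta$ is $O(1+\theta^\beta)$. Therefore
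\[
\big|\cK_1-\varkappa\eta-\cK_1(\theta_*)+\varkappa\eta(\rho_*,\theta_*)\big|\le N|\Lambda-\Lambda_*|^2+N|\rho-\rho_*||\log\theta| .
\]
Let $L(t)=1+\sup_{[t',t]}|\log\theta_*|$, so that $|\log\theta|\le L+|\Lambda-\Lambda_*|$. By H\"older's inequality, the three terms on the right are bounded in absolute value by
\[
o(1)+N\int_{t'}^t\Big(W^2+L(t)W+\tau^{\alpha-1}\big(L(t)+\sqrt\tau\,W\big)\Big).
\]
Since $\varkappa\asymp1$, we conclude that
\begin{equation}\label{down}
\av\eta_{t,\tau_0}\ge\av\eta_{t',\tau(t')}-o(1)L(t).
\end{equation}
Fix $t'$ close to $t_*$ and let $\tau_0\to0$. Then $\log\theta_*(t)\ge-N-L(t)/2$, and so $L$ is bounded. Thus $2/K\le\theta_*\le K/2$ on $[t_0,t_*)$ for some $K\ge K_0$.

\emph{Step 3: Smallness.} Since $W\in L_2$, we can let $t'\uparrow t_*$ in such a way that $(t_*-t')W(t')^2\to0$. Let $\bar\rho=\rho_*(t')$ and $\tau_0\le t_*-t'$. Then $\tau(t')\le N(t_*-t')$, so \eqref{poinc} and \eqref{rdec} give
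\[
\av e_{t',\tau(t')}=e(\bar\rho,\bar\theta)+o(1),\qquad\av\eta_{t',\tau(t')}=\eta(\bar\rho,\bar\theta)+o(1),\qquad\av\rho_{t,\tau_0}=\bar\rho+o(1).
\]
The function $F$ equals $e-\bar\theta\eta$ minus $e(\rho,\bar\theta)-\bar\theta\eta(\rho,\bar\theta)$, and the latter is affine in $\rho$. By \eqref{up} and \eqref{down}, we can therefore choose $t'$ so that $\av F_{t,\tau_0}\le\epsilon/3$ for a.e. $t\in(t',t_*)$.

\emph{Step 4: Passing $t_*$.} If $t_*=0$, we take $t'=0$ and choose $K$ from the data. The bound of Step 3 then holds at the initial time for small $\tau_0$.

In both cases we now fix $\tau=R^2$. We test \eqref{therm}, \eqref{entr}, and the continuity equation with $G_{R^2}(x-X)$ on short intervals which contain $t_*$. All terms except that with $\fD$ are integrals of fixed $L_1$ functions, and they vanish as the interval shrinks. The term with $\fD$ is at most $\epsilon/3$ for small $R$, by \eqref{Ddec} and dominated convergence. This gives $t_R$.
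\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $K$ be given by Lemma \ref{temp}, let $\epsilon$ be small, and take the corresponding $t'$. Choose $t_2\in(t_*,t_1)$ with $t_2\le t_*+\epsilon$. If $\epsilon$ is small enough, Lemma \ref{start} applies on $[t',t_2)$ with this $K$. Take $R=R_k$ with $k$ large, and restrict the rescaled solution to the times before $\min(t_2,t_R)$.

Let $\bar\Theta(t)$ be the least median of $\theta(t)$ in $B_1$. By Lemma \ref{temp} and \eqref{elem}, $|\bar\Theta-\bar\theta|\le N\sqrt\epsilon$. The function $F$ formed with $\bar\Theta$ is at most $N$ times the one formed with $\bar\theta$, plus $N(1+\rho)|\bar\Theta-\bar\theta|^2$. By the Poincar\'e inequality for the median and the definition of $W$,
\[
\cF(\bar\Theta;1)^2\le N\epsilon+N\int_{t'}^{t_2}W^2\le\epsilon_0(K)^2
\]
when $\epsilon$ is small. Proposition \ref{eps} (ii) shows that $(t_*,X(t_*))$ is regular, which is a contradiction.

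Hence no good trajectory meets $\Sigma$, and for every $t$
\[
\int_{\Sigma(t)}\rho(t,x)\,dx=\Pi\big(\{X:X(t)\in\Sigma(t)\}\big)=0 .\qedhere
\]
\end{proof}

\section{Suitable weak solutions and proof of Theorem \ref{thm2}}\label{s5}

We follow the three-level scheme of \cite{FNP} and \cite[Chapter 3]{FN}. From these works we take the solvability of the Galerkin problem and the effective viscous flux argument for the density. A drag force is added so that the mechanical energy balance can be localized.

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\gamma_1>\max(\gamma,4)$ and $l>\gamma_1+1$. For $\varepsilon\in(0,1)$ and $k\ge1$, put
\begin{gather*}
P_k=\rho^\gamma+k^{-1}\rho^{\gamma_1},\qquad h_k=\frac{\rho^\gamma}{\gamma-1}+\frac{\rho^{\gamma_1}}{k(\gamma_1-1)},\\
j=\rho u-\varepsilon\nabla\rho,\qquad\fD_0=k^{-1}|u|^l+\varepsilon h_k''(\rho)|\nabla\rho|^2 .
\end{gather*}
With the data \eqref{data}, we consider
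\begin{equation}\label{app}
\begin{aligned}
&\rho_t+\Div j=0,\\
&(\rho u)_t+\Div(u\otimes j)+\nabla(P_k+\pi)+k^{-1}|u|^{l-2}u=\Div\bS(\nabla u),\\
&e_t+\Div(\theta j+\theta^4u)-\Delta\cK=\Phi(u)+\fD_0-\pi\Div u .
\end{aligned}
\end{equation}

\emph{Step 1: Galerkin solutions and uniform bounds.} Project the second equation onto trigonometric polynomials of bounded degree. For a given $u$ in this space, the other two are scalar parabolic equations. By comparison, their solutions are bounded above and below by positive constants. The fixed point argument of \cite[Section 3.4]{FN} gives a local solution, which is global by the following bounds.

The total energy $\int(\rho|u|^2/2+h_k+e)$ is conserved. Division of the third equation by $\theta$ gives \eqref{entr} with the extra flux $-\varepsilon\log\theta\,\nabla\rho$. Also $\frac d{dt}\int\rho\log\rho\le-\int\rho\Div u$. These facts bound $\nabla\Lambda$ in $L_2$ and $\rho\log\theta$ in $L_{\infty,1}$.

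By the Poincar\'e inequality with weight $\rho$, $\Lambda$ is bounded in $L_2$. Hence $\theta$ is bounded in $L_{\beta+8/3}$, and $e,\pi$ are bounded in $L_{13/6}$. The global mechanical energy balance now bounds $u,\nabla u$ in $L_2$ and $\fD_0$ in $L_1$. These bounds are independent of all parameters. For fixed $k$, the first equation also bounds $\sqrt\varepsilon\nabla\rho$ in $L_2$.

\emph{Step 2: Compactness.} We let the degree tend to infinity, then $\varepsilon\to0$, and then $k\to\infty$. The following holds for each of the three sequences, indexed by $i$, after passing to a subsequence.

By the equations and the Aubin--Lions--Simon lemma, $e_i$ and $\rho_i$ converge strongly in $L_2(H^{-1})$. Thus $\iint e_i(\theta_i-\theta)\to0$, and $\rho_i(\theta_i-\theta)\rightharpoonup0$ in $L_2$. It follows that
\[
\iint\rho_i(\theta_i-\theta)^2+(\theta_i^4-\theta^4)(\theta_i-\theta)\to0 .
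\]
So $\theta_i\to\theta$ a.e., and $\cK$ and $\cK_1$ converge in $L_1$.

As in \cite{Lions,FNP}, $\rho_i\to\rho$ weakly in $L_\gamma$ uniformly in $t$, and $\rho_iu_i\otimes u_i\rightharpoonup\rho u\otimes u$ in $L_1$. Hence
\begin{equation}\label{kin}
\iint\rho_i|u_i-u|^2\to0 .
\end{equation}

\emph{Step 3: The Galerkin limit.} The velocities are bounded in $L_l$, and $l>5$. Both $\rho$ and $1/\rho$ are subsolutions of linear parabolic equations with first order coefficients in $L_l$. By \cite[Chapter III, \S7]{LSU} they are uniformly bounded. Maximal regularity then bounds $\nabla\rho$ in $L_l$, and $\rho_t,D^2\rho$ in $L_2$. So $\rho_i$, $\nabla\rho_i$, and $u_i$ converge a.e., and the limit satisfies the first two equations of \eqref{app}.

These equations give $u_t\in L_2(H^{-1})+L_{l'}$. We may therefore test the second one with $\phi u$, and obtain
\begin{multline}\label{appmech}
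\big(\tfrac12\rho|u|^2+h_k\big)_t+\Div\big(\tfrac12|u|^2j+(h_k+P_k+\pi)u-\bS(\nabla u)u\big)\\
-\varepsilon\Delta h_k+\Phi(u)+\fD_0=\pi\Div u .
\end{multline}
Comparison with the energy balance of the Galerkin solutions shows that $\Phi(u_i)+\fD_{0,i}$ converges without defect. Hence the third equation of \eqref{app} holds as well. The entropy inequality is preserved by lower semicontinuity.

\emph{Step 4: The limits $\varepsilon\to0$ and $k\to\infty$.} The drag force is $O(k^{-1/l})$ in $L_{l'}$. We do not identify its limit as $\varepsilon\to0$.

For fixed $k$, test the momentum equation with $\nabla\Delta^{-1}(\rho-\fint\rho)$. As in \cite[Section 3]{FNP}, this bounds $P_k$ in $L_{1+1/\gamma_1}$. The products of $\varepsilon\nabla\rho$ with $1$, $u$, $|u|^2$, $\theta$, and $\log\theta$ tend to zero in $L_1$.

For $\varepsilon=0$, test with $\nabla\Delta^{-1}(b-\fint b)$, where $b$ is a smooth truncation of $P_k^{\vartheta}$. Here $\vartheta>1/3$ is so close to $1/3$ that $1/\gamma+1/3+\vartheta\le1$ and $\vartheta\le1/3+1/(2l)$. The functions $b$ and $\rho b'$ are bounded in $L_{\infty,1/\vartheta}$, so the test function is bounded in $L_{\infty,l}$. The computation in Step 3 of Lemma \ref{mstep}, with $u$ in place of $v$ and $w$, then bounds $P_k$ in $L_{1+\vartheta}$ uniformly in $k$.

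In both limits the temperature converges strongly, and the pressure is increasing in $\rho$. The drag does not affect the effective viscous flux identity, because the test functions used in it converge strongly in $L_l$. So the argument of \cite[Sections 3.6 and 3.7]{FN} gives $\rho_i\to\rho$ a.e. In particular, $e$ and $\pi$ converge in $L_2$.

We turn to the fluxes in \eqref{appmech}. By \eqref{kin}, $\rho_i|u_i|^2$ converges in $L_1$. It is bounded in $L_{\infty,1}$, and in $L_{2,q_1}$ with $1/q_1=2/3+1/(2\gamma)<5/6$. So it converges in $L_{2,6/5}$.

The functions $P_k$ and $h_k$ converge in $L_{l'}$ as $\varepsilon\to0$. As $k\to\infty$ they converge in $L_{4/3}$, and hence in $L_{2,6/5}$. The velocities converge weakly in the dual spaces. So all the fluxes except the viscous one converge weakly in $L_1$, and the same is true for those in the thermal and entropy relations.

\emph{Step 5: The defect measures.} Choose a diagonal sequence of solutions of \eqref{app} along which all these convergences hold, including \eqref{kin}. Put $w_i=u_i-u$. Let $\fD$ and $\fF$ be weak limits of $\Phi(w_i)+\fD_{0,i}$ and $\bS(\nabla w_i)w_i$. Then Definition \ref{def} (i) and (ii) hold; the continuity of $\rho$ in $L_1$ follows from \cite{DL}.

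It remains to check (iii). By exhaustion, it suffices to consider a tube $U'$ over a compact time interval, with slightly smaller balls $B(t)$, in which the vacuum fills at most half of each ball. We claim that for large $i$, all $t$, and all $f\in H^1(B(t))^3$,
\begin{equation}\label{kp}
\int_{B(t)}|f|^2\le N_1\varsigma^2\int_{B(t)}\Phi(f)+N_2\int_{B(t)}\rho_i(t)|f|^2,
\end{equation}
where $N_1$ depends only on $\mu$, and $N_2$ is independent of $i$, $t$, and $f$.

Suppose not. By Korn's inequality for the trace-free symmetric gradient, and the uniform weak convergence of $\rho_i$, there are a time $t$ and a field $f$ with
\[
\int_{B(t)}|f|^2=1,\qquad N_1\varsigma^2\int_{B(t)}\Phi(f)\le1,\qquad f=0\ \text{ on }\{\rho(t)>0\}.
\]
For fields which vanish on half of a ball, the Korn--Poincar\'e inequality \cite[Appendix]{FN} gives $\|f\|_6^2\le N(\mu)\int\Phi(f)$. So $1\le\varsigma^2\|f\|_6^2\le N(\mu)/N_1$, which is false for large $N_1$.

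By \eqref{kp}, \eqref{kin}, and $|\bS(\nabla w_i)|^2\le N\Phi(w_i)$,
\[
\limsup_i\int_{U'}|\bS(\nabla w_i)||w_i|\le N\varsigma\limsup_i\int_{U'}\Phi(w_i)\le N\varsigma\,\fD(U).
\]
Letting $U'$ increase to $U$, we obtain (iii).
\end{proof}

\end{document}
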